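\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\supp}{\operatorname{supp}}

\title{Uniform estimates for oscillatory integrals\\ and dispersion on general lattice graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
You and Zhan recently found the decay rate $|t|^{-(2d+1)/6}$ of the wave equation on the nearest-neighbour lattice $\Z^d$, $d\geq5$, by separating variables. On other lattices one meets Arnold's problem of estimating an oscillatory integral uniformly under perturbation of the phase. We prove that every smooth phase, in any number of variables, satisfies such a uniform estimate with every exponent below its complex oscillation index. The exponent is optimal for all semi-quasihomogeneous phases and for all phases with a convenient Newton diagram that is nondegenerate over $\C$. We deduce a dispersive estimate for every stable translation-invariant lattice. In particular, for $d\geq4$ the rate $|t|^{-(2d+1)/6}$ survives, up to a power of $\log|t|$, every small change of the couplings.
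\end{abstract}

\section{Introduction}

The wave equation on a lattice models the small vibrations of a crystal, and its decay estimates are the basic tool for the corresponding nonlinear equations. Atoms also interact beyond their nearest neighbours, so we allow general couplings. Let $d\geq2$, let $J:\Z^d\to\R$ be even and exponentially decaying, and consider
\[
\partial_t^2u(x,t)=\sum_{y\in\Z^d}J(y)\bigl(u(x+y,t)-u(x,t)\bigr).
\]
Its fundamental solution is
\[
G_J(x,t)=\frac1{(2\pi)^d}\int_{\T^d}e^{ix\cdot\xi}\,\frac{\sin(t\omega_J(\xi))}{\omega_J(\xi)}\,d\xi,
\qquad
\omega_J(\xi)^2=\sum_yJ(y)(1-\cos y\cdot\xi).
\]
We assume that $J$ is \emph{stable}, that is, $\omega_J(\xi)^2\geq c|\xi|^2$ on $[-\pi,\pi]^d$ for some $c>0$. This covers every connected Cayley graph of $\Z^d$ with finitely many generators and positive weights. The standard lattice is given by $J_0=\mathbf 1_{\{|y|=1\}}$.

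For $J=J_0$, the decay rate was determined by Schultz \cite{Sch} for $d=2,3$, by Bi, Cheng and Hua \cite{BCH1,BCH2} for $d=4,5$, and by You and Zhan \cite{YZ} for all $d\geq5$, where it is $|t|^{-\sigma_d}$ with
\[
\sigma_d=\frac{2d+1}{6}.
\]
See also \cite{CI} for the Klein--Gordon equation and \cite{Chen} for the Fermi surfaces of this lattice. The proof in \cite{YZ} uses that $\omega_{J_0}^2$ is a sum of functions of one variable. A single diagonal coupling, however weak, destroys this structure.

Without separation of variables, one has to bound
\[
I(\lambda;g,a)=\int_{\R^n}e^{i\lambda g(x)}a(x)\,dx
\]
uniformly over all phases $g$ near a given degenerate phase $f$. Arnold \cite{Ar} conjectured that the decay exponent of $f$ itself is such a uniform exponent. This is true for $n=1$ by van der Corput's lemma, and for analytic phases with $n=2$ by a theorem of Karpushkin \cite{Ka2}; see also \cite{IM}. Varchenko \cite{Va} showed that it is false for $n\geq3$. In higher dimensions, sharp uniform estimates have been obtained for particular classes of singularities, for example in \cite{Du,Ka1,BCH2}. The stability theorems for sublevel sets and negative powers \cite{PSS,DK} concern exponents up to $1$, whereas the exponents on lattices are of size $d/3$.

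We work with the \emph{complex oscillation index} $\alpha(f,x)\in[0,\infty]$, also called the minimal exponent. It is an algebraic invariant of the Taylor series of $f$ at $x$, recalled in Section~\ref{sec:index}, and it is infinite unless $x$ is a critical point. We normalize it to be positive, so that a Morse critical point has index $n/2$. It is known to bound the decay of each individual integral \cite{Ma1} and to be semicontinuous \cite{St,MP}. These two facts give no control of the constants when critical points coalesce. Our main result provides this control.

\begin{theorem}\label{thm:main}
Let $f$ be a smooth real function on an open set $U\subset\R^n$, and let $K\subset U$ be compact. Suppose that $0<\beta<\alpha(f,x)$ for every $x\in K$. Then there are $N,\delta,C>0$ such that
\begin{equation}\label{eq:main}
|I(\lambda;g,a)|\leq C\lambda^{-\beta}\|a\|_{C^N}
\end{equation}
for all $\lambda\geq1$, all $a\in C^N$ supported in $K$, and all real $g$ with $\|g-f\|_{C^N(U)}\leq\delta$.
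\end{theorem}

The \emph{uniform oscillation index} of $f$ at a point is the supremum of the $\beta$ for which \eqref{eq:main} holds with $K$ a neighbourhood of that point. Theorem~\ref{thm:main} shows that it is at least the complex index. For the following two large classes of phases this determines it.

\begin{corollary}\label{cor:newton}
Let $f$ be smooth and real, with $f(0)=0$ and $\nabla f(0)=0$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $f=f_0+{}$terms of higher weighted degree, where $f_0$ is weighted homogeneous of degree $1$ for weights $w_j\in(0,1)$ and has an isolated critical point in $\C^n$. Then the uniform oscillation index of $f$ at $0$ equals $w_1+\dots+w_n$.
\item Suppose that the Newton polyhedron of $f$ meets every coordinate axis, and that the part of $f$ on each compact face has no critical point in $(\C\setminus\{0\})^n$. Then the uniform oscillation index of $f$ at $0$ equals $1/h$, where $h$ is the Newton distance.
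\end{enumerate}
\end{corollary}

For instance, every form of degree $m\geq2$ that is nonsingular over $\C$ has uniform index $n/m$. When $h>1$, the individual index in (ii) is also $1/h$ by \cite{Va}. So Arnold's conjecture holds for the generic phase with any given convenient Newton diagram of distance $h>1$. Complex critical points cannot be ignored here: $|x|^4$ has individual index $n/4$, while its perturbations $(|x|^2-\varepsilon)^2$ give only $\lambda^{-1/2}$.

We return to lattices. Write $\alpha^*(f,x)$ for the index at $x$ of $z\mapsto f(z)-\nabla f(x)\cdot z$, and set
\[
\sigma(J)=\min\Bigl\{\frac{d-1}{2},\ \inf_{\xi\in\T^d\setminus\{0\}}\alpha^*(\omega_J,\xi)\Bigr\}.
\]

\begin{theorem}\label{thm:lattice}
\begin{enumerate}[label=(\roman*)]
\item For every stable $J$ we have $\sigma(J)>0$, and there are $C,\kappa\geq0$ such that
\[
|G_J(x,t)|\leq C(1+|t|)^{-\sigma(J)}\log^\kappa(2+|t|),\qquad(x,t)\in\Z^d\times\R.
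\]
\item For $d\geq4$ there are $N,\delta>0$ such that $\sigma(J)\geq\sigma_d$ whenever
\[
\sum_y(1+|y|)^N|J(y)-J_0(y)|\leq\delta.
\]
If such a $J$ is also invariant under permutations of the coordinates, then $\sigma(J)=\sigma_d$, and $\sup_x|G_J(x,t)|\geq c|t|^{-\sigma_d}$ for some $c>0$ and all large $|t|$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:main} uses no classification of singularities. Consider first a polynomial phase. The $2q$-th moment of $I$ over the coefficients of the phase is a \emph{single} oscillatory integral in many variables. By the Thom--Sebastiani formula and the restriction theorem of Musta\c t\u a and Popa, the index of its phase exceeds $2q\beta$. Passing from the moment to a pointwise bound costs a power of $\lambda$ that does not depend on $q$, and this loss is negligible after taking the $2q$-th root. Smooth phases are then reduced to polynomials by Taylor expansion on small cubes. Bounding one member of a family by high moments is an old idea in the theory of exponential sums, going back to Mordell \cite{Mo}. To our knowledge, its combination with minimal exponents is new.

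The same arguments apply to two related problems. Proposition~\ref{prop:analytic} below holds for any real analytic dispersion relation, and so covers the Schr\"odinger and Klein--Gordon equations on all these lattices. Theorem~\ref{thm:main}, applied to height functions, bounds the Fourier transform of a smooth measure on any smooth hypersurface.

We mention two limitations. We do not determine the power $\kappa$, and for $J=J_0$, $d\geq5$, the result of \cite{YZ} is more precise, since it has $\kappa=0$. (Logarithms do occur in general, as for the phase $x_1x_2x_3$.) We also do not decide whether the uniform and complex indices agree for every phase.

\section{Preliminaries}

We write $A\lesssim B$ for $A\leq CB$, where $C$ does not depend on $\lambda$, on $t$, or on the parameters over which an estimate is claimed to be uniform. We use $\widehat a(\eta)=\int e^{-i\eta\cdot x}a(x)\,dx$, and $T^N_xf$ denotes the Taylor polynomial of $f$ of degree $N$ at $x$.

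\subsection{The complex oscillation index}\label{sec:index}

Let $P$ be a nonconstant complex polynomial in $n$ variables, let $x\in\C^n$, and put $p=P-P(x)$. The local Bernstein--Sato polynomial is the monic polynomial $b$ of least degree such that
\begin{equation}\label{eq:BS}
b(s)\,p^s=D(s)\,p^{s+1},
\end{equation}
where $D(s)$ is a polynomial in $s$ whose coefficients are holomorphic differential operators near $x$. It is divisible by $s+1$, and its roots are negative rational numbers \cite{Kas}. Put $\widetilde b(s)=b(s)/(s+1)$, and let $\alpha(P,x)$ be the least number $\alpha$ with $\widetilde b(-\alpha)=0$. If $\widetilde b=1$, which happens exactly when $\nabla P(x)\neq0$, we put $\alpha(P,x)=\infty$. Constant polynomials are given index $0$.

The index is unchanged by holomorphic changes of coordinates and by multiplying $P$ by a nonzero constant. The monomial $z^m$, $m\geq2$, has index $1/m$ at $0$. We use the following known results.

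\begin{lemma}\label{lem:known}
Let $P$ and $Q$ be complex polynomials.
\begin{enumerate}[label=(\roman*)]
\item If $L$ is an affine subspace through $x$, then $\alpha(P,x)\geq\alpha(P|_L,x)$.
\item The index of $P(z)+Q(z')$ at $(x,x')$ is $\alpha(P,x)+\alpha(Q,x')$.
\item On polynomials of bounded degree, $(P,x)\mapsto\alpha(P,x)$ is lower semicontinuous.
\item If $P-P(x)$ vanishes to order at least $m\geq2$ at $x$, then $\alpha(P,x)\leq n/m$.
\item Suppose that $P(x)=0$ and that $P$ has no multiple factor. Let $\pi$ be a log resolution of $\{P=0\}$ that is an isomorphism over $\{P\neq0\}$ and has smooth strict transform. If $P\circ\pi$ and the Jacobian of $\pi$ vanish to orders $a_i$ and $b_i$ along the exceptional divisors, then $\alpha(P,x)\geq\min_i(b_i+1)/a_i$.
\end{enumerate}
\end{lemma}

Parts (i), (iii) and (iv) are \cite[Theorem E]{MP}, and (v) is \cite[Corollary D]{MP}. Part (ii) is the Thom--Sebastiani formula \cite{Sa2,MSS}; see also \cite[Section 6]{MP}.

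Restricting $P(z)+Q(z')$ to the diagonal gives $\alpha(P+Q,x)\leq\alpha(P,x)+\alpha(Q,x)$. By (iv), two polynomials with the same Taylor polynomial of degree $N\geq1$ at a critical point therefore have indices that differ by at most $n/(N+1)$, as observed in \cite{MP}. So for a smooth function $f$ we may define
\[
\alpha(f,x)=\lim_{N\to\infty}\alpha(T^N_xf,x),
\]
and at a critical point we have
\begin{equation}\label{eq:jet}
|\alpha(f,x)-\alpha(T^N_xf,x)|\leq\frac n{N+1}.
\end{equation}
A critical point has \emph{finite multiplicity} if the partial derivatives of $f$ generate an ideal of finite codimension $\mu$ in the ring of formal power series. For analytic $f$, this means that it is isolated among the complex critical points.

\begin{lemma}\label{lem:semi}
Let $f$ be smooth near $x$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha(f,x)>\beta$, there is $N$ such that $\alpha(g,y)>\beta$ whenever $(T^N_yg,y)$ is close enough to $(T^N_xf,x)$.
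\item If $x$ is a critical point of finite multiplicity, the same holds with the conclusion $\alpha(g,y)\geq\alpha(f,x)$.
\item Let $f_0$ be a polynomial that is weighted homogeneous of degree $1$ for positive weights. If every Taylor monomial of $f-f_0$ at $0$ has weight greater than $1$, then $\alpha(f,0)\geq\alpha(f_0,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose $N$ with $\alpha(f,x)>\beta+2n/(N+1)$, and combine \eqref{eq:jet} with Lemma~\ref{lem:known}~(iii).

Part (ii) is the semicontinuity theorem for isolated singularities \cite{St}, and it can be deduced from (i) as follows. Having multiplicity at most $\mu$ is an open condition on the $(\mu+1)$-jet, and such a critical point is determined by that jet up to a change of coordinates \cite{AGV}. Its index $\alpha$ is a rational number in $(0,n/2]$. Moreover, $e^{2\pi i\alpha}$ is an eigenvalue of the monodromy \cite{Ma2}, which is an integer matrix of size at most $\mu$. So only finitely many values of $\alpha$ occur nearby, and (i) applies.

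For (iii), the functions $\tau^{-1}f(\tau^{w_1}x_1,\dots,\tau^{w_n}x_n)$ all have index $\alpha(f,0)$ at $0$. Their jets converge to those of $f_0$ as $\tau\to0$, so (i) gives the claim.
\end{proof}

Suppose that the Hessian of $f$ at $x$ has rank $r$, and let $\mathcal C$ be the cubic Taylor term of $f$ restricted to the kernel of the Hessian. Give weight $1/3$ to coordinates on the kernel and weight $1/2$ to complementary coordinates. Then Lemma~\ref{lem:semi}~(iii) and Lemma~\ref{lem:known}~(ii) yield
\begin{equation}\label{eq:rank}
\alpha^*(f,x)\geq\frac r2+\alpha(\mathcal C,0)\geq\frac r2.
\end{equation}

\subsection{Oscillatory integrals}

The next lemma is an averaged form of Malgrange's estimate \cite{Ma1} for one fixed phase. We include a proof because we need it for non-isolated critical points. The identity \eqref{eq:micro} below is a version of Saito's description of $\widetilde b$ as a microlocal $b$-function \cite{Sa2}.

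\begin{lemma}\label{lem:single}
Let $\Phi$ be a real polynomial on $\R^m$, let $A\in C_c^\infty(\R^m)$, and let $\psi\in C_c^\infty(0,\infty)$. If $\alpha(\Phi,x)>\gamma>0$ for every $x\in\supp A$, then
\[
F(\lambda;A,\psi):=\int_0^\infty I(\lambda u;\Phi,A)\,\psi(u)\,du=O(\lambda^{-\gamma})\qquad(\lambda\geq1).
\]
\end{lemma}

\begin{proof}
We have $F=\int\widehat\psi(-\lambda\Phi(x))A(x)\,dx$, so the region where $\Phi$ stays away from $0$ contributes a rapidly decreasing term. By a partition of unity, we may assume that $A$ is supported in a neighbourhood $V$ of a point $x_0$ with $\Phi(x_0)=0$ and $\alpha(\Phi,x_0)>\gamma$, and that \eqref{eq:BS} holds on $V$ with $p=\Phi$.

Setting $s=-1$ in \eqref{eq:BS} gives $D(-1)1=0$. Hence $D(s)=(s+1)D_1(s)+\sum_jR_j\partial_j$ for some differential operators $D_1(s)$ and $R_j$. Division by $s+1$ gives
\begin{equation}\label{eq:reduced}
\widetilde b(s)\Phi^s=D_1(s)(\Phi\cdot\Phi^s)+\sum_jR_j(\partial_j\Phi\cdot\Phi^s).
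\end{equation}
The expressions $e_k=s(s-1)\cdots(s-k+1)\Phi^{s-k}$, $k\geq0$, are linearly independent over functions of $x$, and they satisfy
\[
\partial_je_k=(\partial_j\Phi)e_{k+1},\qquad se_k=ke_k+\Phi e_{k+1}.
\]
The functions $(i\lambda)^ke^{i\lambda\Phi}$ satisfy the same relations, with $\theta=\lambda\partial_\lambda$ in place of $s$. So \eqref{eq:reduced} remains true when $\Phi^s$ is replaced by $e^{i\lambda\Phi}$ and $s$ by $\theta$. Since
\[
\Phi e^{i\lambda\Phi}=(i\lambda)^{-1}\theta e^{i\lambda\Phi},\qquad
(\partial_j\Phi)e^{i\lambda\Phi}=(i\lambda)^{-1}\partial_je^{i\lambda\Phi},
\]
we obtain finitely many differential operators $S_k$ on $V$ such that
\begin{equation}\label{eq:micro}
\widetilde b(\theta)e^{i\lambda\Phi}=\lambda^{-1}\sum_kS_k\theta^ke^{i\lambda\Phi}.
\end{equation}

Replace $\lambda$ by $\lambda u$, multiply by $A(x)\psi(u)$, and integrate by parts in $x$ and $u$. This gives
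\[
\widetilde b(\theta)F(\lambda;A,\psi)=\lambda^{-1}\sum_kF(\lambda;A_k,\psi_k),
\qquad A_k\in C_c^\infty(V),\quad\psi_k\in C_c^\infty(0,\infty).
\]
The operator $\widetilde b(\theta)$ is a product of factors $\theta+\rho$ with $\rho>\gamma$. If $(\theta+\rho)y=O(\lambda^{-\tau})$ and $\tau<\rho$, then integrating $(\lambda^\rho y)'$ shows that $y=O(\lambda^{-\tau})$. Therefore, if all the functions $F$ with amplitude in $C_c^\infty(V)$ are $O(\lambda^{-\tau})$, then they are all $O(\lambda^{-\min(\tau+1,\gamma)})$. Starting from $\tau=0$, we reach $\gamma$ in finitely many steps.
\end{proof}

\section{High moments and polynomial phases}

Let $\mathcal P_L$ be the space of real polynomials of degree at most $L$ on $\R^n$. The following proposition is the central step of the paper.

\begin{proposition}\label{prop:poly}
Let $\mathcal K\subset\mathcal P_L$ be compact, and let $\chi\in C_c^\infty(\R^n)$ be real. Suppose that $\alpha(P,x)>\beta>0$ on $\mathcal K\times\supp\chi$. Then
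\[
\sup_{P\in\mathcal K}|I(\lambda;P,\chi)|\lesssim\lambda^{-\beta}\qquad(\lambda\geq1).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:known}~(iii) and compactness, there are $\beta'>\beta$ and a nonnegative $\rho\in C_c^\infty(\mathcal P_L)$, equal to $1$ near $\mathcal K$, such that $\alpha(P,x)>\beta'$ on $\supp\rho\times\supp\chi$. Fix a nonnegative $\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$. Put $m=\dim\mathcal P_L+1$, and choose an integer $q$ with
\begin{equation}\label{eq:q}
2q(\beta'-\beta)>(\beta+1)m.
\end{equation}

On $(\R^n)^{2q}\times\mathcal P_L$, consider the polynomial and the amplitude
\[
\Phi(x^1,\dots,x^{2q},P)=\sum_{j=1}^{2q}(-1)^jP(x^j),\qquad A=\rho(P)\prod_{j=1}^{2q}\chi(x^j).
\]
They are chosen so that
\[
I(\lambda;\Phi,A)=\int_{\mathcal P_L}|I(\lambda;P,\chi)|^{2q}\rho(P)\,dP.
\]
At a point of $\supp A$, restrict $\Phi$ to the affine subspace on which $P$ is fixed. The restriction is a sum of polynomials in separate variables. By Lemma~\ref{lem:known}~(i) and (ii),
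\[
\alpha\bigl(\Phi,(x^1,\dots,x^{2q},P)\bigr)\geq\sum_{j=1}^{2q}\alpha(P,x^j)>2q\beta'.
\]
Lemma~\ref{lem:single} now gives
\begin{equation}\label{eq:moment}
\iint|I(\lambda u;P,\chi)|^{2q}\rho(P)\psi(u)\,dP\,du\lesssim\lambda^{-2q\beta'}.
\end{equation}

Suppose that $|I(\lambda;P_0,\chi)|\geq\lambda^{-\beta}$ for some $P_0\in\mathcal K$. On bounded sets, the function $(u,P)\mapsto I(\lambda u;P,\chi)$ has Lipschitz constant $O(\lambda)$. Its modulus is therefore at least $\frac12\lambda^{-\beta}$ on a ball of radius $c\lambda^{-\beta-1}$ about $(1,P_0)$, and $\rho\psi=1$ on this ball. By \eqref{eq:moment},
\[
\lambda^{-2q\beta-(\beta+1)m}\lesssim\lambda^{-2q\beta'}.
\]
In view of \eqref{eq:q}, this forces $\lambda$ to be bounded, independently of $P_0$. For bounded $\lambda$ the assertion is trivial.
\end{proof}

\section{The upper bounds}

We first pass from polynomial phases to smooth ones.

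\begin{proof}[Proof of Theorem~\ref{thm:main}]
By a partition of unity, it suffices to treat amplitudes supported in a small ball about a given $x_0\in K$. Choose $\beta_1$ with $\beta<\beta_1<\alpha(f,x_0)$, and $\varepsilon\in(0,1/2)$ with $n\varepsilon\leq\beta_1-\beta$. Then choose $L\geq1$ so large that
\[
\varepsilon(L+1)\geq1,\qquad\alpha(T^L_{x_0}f,x_0)>\beta_1.
\]
By Lemma~\ref{lem:known}~(iii), there are a closed ball $\mathcal K\subset\mathcal P_L$ centred at $T^L_{x_0}f$ and a real cutoff $\chi$, equal to $1$ near $x_0$, such that $\alpha>\beta_1$ on $\mathcal K\times\supp\chi$.

Fix an integer $N>\max(L+1,n+2\beta_1)$. Choose a closed ball $B\subset U$ about $x_0$ on which $\chi=1$. If $B$, $\delta$ and $c>0$ are small enough, then
\begin{equation}\label{eq:inK}
T^L_yg+v\cdot x\in\mathcal K\qquad\text{for }y\in B,\quad|v|\leq c,\quad\|g-f\|_{C^N}\leq\delta.
\end{equation}

Let $a$ be supported in $B$, with $\|a\|_{C^N}\leq1$. Put $h=\lambda^{-\varepsilon}$. A partition of unity at scale $h$ splits $a$ into $O(h^{-n})$ pieces $a_\nu$. Each is supported in $B$ within distance $O(h)$ of a point $y_\nu\in B$, and satisfies $|\partial^\gamma a_\nu|\lesssim h^{-|\gamma|}$ for $|\gamma|\leq N$. Set
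\[
P_\nu=T^L_{y_\nu}g,\qquad b_\nu=e^{i\lambda(g-P_\nu)}a_\nu.
\]
Since $\lambda h^{L+1}\leq1$, we have $\lambda|\partial^\gamma(g-P_\nu)|\lesssim h^{-|\gamma|}$ on $\supp a_\nu$ for $|\gamma|\leq N$. Hence
\[
|\widehat b_\nu(\eta)|\lesssim h^n(1+h|\eta|)^{-N}.
\]
As $b_\nu=\chi b_\nu$, Fourier inversion gives
\[
I(\lambda;g,a_\nu)=\frac1{(2\pi)^n}\int\widehat b_\nu(\eta)\,I(\lambda;P_\nu+\lambda^{-1}\eta\cdot x,\chi)\,d\eta.
\]
The region $|\eta|\leq c\lambda$ contributes $O(\lambda^{-\beta_1})$, by \eqref{eq:inK} and Proposition~\ref{prop:poly}. The rest contributes $O((h\lambda)^{n-N})=O(\lambda^{-\beta_1})$. Summing over $\nu$, we obtain $|I(\lambda;g,a)|\lesssim\lambda^{n\varepsilon-\beta_1}\leq\lambda^{-\beta}$.
\end{proof}

For analytic phases, the small power loss can be replaced by a logarithm. A function is called \emph{constructible} if it is a finite sum of terms $g_0\log g_1\cdots\log g_k$, where the $g_j$ are globally subanalytic and $g_1,\dots,g_k>0$. We use two facts about this class. First, parametric integrals of bounded globally subanalytic functions over bounded sets are constructible \cite{CLR,CM}. Second, constructible functions are definable in an o-minimal structure \cite{DM}. Hence, as functions of one variable, they have a number of intervals of monotonicity that is bounded uniformly in the other variables.

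\begin{lemma}\label{lem:log}
Let $Z$ be a bounded open box, let $\sigma>0$, and let $\Psi(z,\delta)$ be continuous and constructible on $Z\times(0,1)$. If $|\Psi|\leq C_\beta\delta^\beta$ for every $\beta<\sigma$, then $|\Psi|\lesssim\delta^\sigma\log^\kappa(2/\delta)$ for some $\kappa$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_r$ be the subanalytic functions that occur in $\Psi$, and put $m=\dim Z+1$. Let $\Gamma$ be the graph of $(g_1,\dots,g_r)$ over a dense open subanalytic set on which these functions are analytic. Its closure $\overline\Gamma$ in $\R^m\times(\R P^1)^r$ is compact and subanalytic of dimension $m$, and $\overline\Gamma\setminus\Gamma$ has smaller dimension.

By the uniformization theorem \cite[Theorem 0.1]{BM}, $\overline\Gamma$ is the analytic image of a compact analytic manifold of dimension $m$. We may discard the components on which the map has rank less than $m$ everywhere. A dense subset of what remains then maps into $\Gamma$. On this manifold, $\delta$ is analytic and the $g_j$ are locally quotients of analytic functions. By resolution of singularities \cite[Section 4]{BM}, we may pass to finitely many small charts in which $\delta$ and each nonzero $g_j$ is a Laurent monomial times a unit.

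After reflections of the coordinates, it suffices by continuity to prove the bound on a small cube $(0,\varrho)^m$ on which
\[
\delta=y^e\cdot(\text{unit}),\qquad\Psi=\sum_k\phi_k(y)\prod_{i=1}^m(\log y_i)^{k_i}.
\]
Here all $e_i\geq0$, the sum is finite, and each $\phi_k$ is a convergent power series divided by a monomial.

Fix $i$ and let $y_i\to0$ with the other variables fixed. The hypothesis shows that the coefficient of $y_i^j(\log y_i)^l$ in $\Psi$ vanishes if $j<\sigma e_i$, and also if $e_i=j=0<l$. The monomials in the logarithms of the other variables are linearly independent over meromorphic functions. Hence each $\phi_k$ vanishes to order at least $\sigma e_i$ along $y_i=0$, and to order at least $1$ if $e_i=0<k_i$. It follows that, for some $l$,
\[
|\Psi|\lesssim y^{\sigma e}\prod_{e_i>0}|\log y_i|^{l}.
\]
Finally, $|\log y_i|\lesssim\log(2/\delta)$ whenever $e_i>0$.
\end{proof}

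\begin{proposition}\label{prop:analytic}
Let $f$ be real analytic on an open set $U\subset\R^n$, and suppose that $\alpha^*(f,x)\geq\sigma>0$ on $U$. For every $a\in C_c^\infty(U)$ there is $\kappa$ such that
\[
\sup_{v\in\R^n}|I(\lambda;f+v\cdot x,a)|\lesssim\lambda^{-\sigma}\log^\kappa\lambda\qquad(\lambda\geq2).
\]
\end{proposition}

\begin{proof}
For every $v$, the index of $f+v\cdot x$ is at least $\sigma$ at each point of $U$. Apply Theorem~\ref{thm:main} with a finite covering when $v$ is bounded, and integrate by parts when $v$ is large. For each $\chi\in C_c^\infty(U)$ and $0<\beta<\sigma$, this gives
\begin{equation}\label{eq:eps}
\sup_v|I(\lambda;f+v\cdot x,\chi)|\lesssim_\beta\lambda^{-\beta}.
\end{equation}

We may assume that $a$ is supported in an open ball $B(x_0,r)$ whose closure lies in $U$. Put
\[
a_0(x)=(r^2-|x-x_0|^2)_+^n,\qquad E(\lambda,v)=I(\lambda;f+v\cdot x,a_0).
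\]
Write $a_0=\chi a_0$ with $\chi\in C_c^\infty(U)$. Since $\widehat a_0\in L^1$, Fourier inversion and \eqref{eq:eps} give $|E(\lambda,v)|\lesssim_\beta|\lambda|^{-\beta}$ for all real $\lambda\neq0$ and all $v$.

Let $\phi$ be the function with $\widehat\phi(\tau)=\tau^{-2}(1-\cos\tau)^k$, where $k\geq\sigma+1$ is an integer. It is continuous, piecewise linear and compactly supported. Fix $R>0$. For $v\in(-R,R)^n$, $y\in\R$ and $0<\delta<1$, set
\[
\Psi(v,y,\delta)=\int\phi\Bigl(\frac{f(x)+v\cdot x-y}{\delta}\Bigr)a_0(x)\,dx
=\frac1{2\pi}\int\widehat\phi(\tau)e^{-i\tau y/\delta}E(\tau/\delta,v)\,d\tau.
\]
By the first expression, $\Psi$ is continuous and constructible, and it vanishes for large $|y|$. By the second, $|\Psi|\lesssim_\beta\delta^\beta$ for every $\beta<\sigma$. Lemma~\ref{lem:log} gives $|\Psi|\lesssim\delta^\sigma\log^\kappa(2/\delta)$.

We recover $E$ from $\Psi$ by an argument taken from the stationary set method \cite{BGZZ}. We have
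\[
\widehat\phi(1)E(\lambda,v)=\lambda\int e^{i\lambda y}\Psi(v,y,1/\lambda)\,dy.
\]
The right side is bounded by the total variation of $\Psi$ in $y$. This is $O(\sup_y|\Psi|)$, because the number of intervals of monotonicity is uniformly bounded. Since $\widehat\phi(1)\neq0$, we obtain $|E(\lambda,v)|\lesssim\lambda^{-\sigma}\log^\kappa\lambda$ for $|v|<R$.

Finally, write $a=a_0b$ with $b\in C_c^\infty$, and expand $b$ in plane waves. Frequencies larger than $\lambda$ contribute a rapidly decreasing term, and the others shift $v$ by at most $1$. This proves the bound for $|v|<R-1$. If $R$ is large, integration by parts handles the remaining $v$.
\end{proof}

We now apply these results to lattices.

\begin{proof}[Proof of Theorem~\ref{thm:lattice} (i)]
Near $0$ we have $\omega_J^2=Q(\xi)+O(|\xi|^4)$, where $Q$ is a positive definite quadratic form. As $\mu\to0$, the functions $\mu^{-1}\omega_J(\mu\zeta)$ converge smoothly on $1/2\leq|\zeta|\leq2$ to $\sqrt{Q(\zeta)}$, whose Hessian has rank $d-1$. So the Hessian of $\omega_J$ has rank at least $d-1$ near $0$, and $\alpha^*\geq(d-1)/2$ there by \eqref{eq:rank}.

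In particular, the analytic function $\omega_J$ is not affine near any point of $\T^d\setminus\{0\}$. Restricting to a line shows that $\alpha^*(\omega_J,\xi)>0$ at every such point. Lemma~\ref{lem:semi}~(i) and compactness then give $\sigma(J)>0$.

The bound is trivial for $|t|\leq2$. For $|t|\geq2$, split the frequencies near $0$ into dyadic shells $|\xi|\sim\mu$. After rescaling, stationary phase in $d-1$ variables bounds the contribution of a shell by $C\mu^{d-1}(\mu|t|)^{-(d-1)/2}$, uniformly in $x$. The sum over $\mu$ is $O(|t|^{-(d-1)/2})$. On the rest of the torus, use a partition of unity and apply Proposition~\ref{prop:analytic} to $f=\pm\omega_J$.
\end{proof}

For part (ii), the only input about the standard lattice is the following computation at individual points. The description of the Hessian agrees with that in \cite{BCH1}.

\begin{lemma}\label{lem:standard}
Let $d\geq4$, let $\omega=\omega_{J_0}$, and let $\xi^0\in\T^d\setminus\{0\}$. Then $\xi^0$ is a critical point of finite multiplicity of $\omega(\xi)-\nabla\omega(\xi^0)\cdot\xi$, and $\alpha^*(\omega,\xi^0)\geq\sigma_d$.
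\end{lemma}

\begin{proof}
Put $v=\nabla\omega(\xi^0)$. The complex critical points near $\xi^0$ satisfy $\sin\xi_j=v_j\omega(\xi)$ for all $j$. At these points, $Y=\omega^2$ is a root of
\[
\prod_{\epsilon\in\{\pm1\}^d}\Bigl(Y-2d+2\sum_j\epsilon_j\sqrt{1-v_j^2Y}\Bigr),
\]
which is a monic polynomial of degree $2^d$. So $\omega$, and with it each $\sin\xi_j$, takes only finitely many values on the critical set. Thus $\xi^0$ is isolated.

Write $c_j=\cos\xi_j^0$ and $s_j=\sin\xi_j^0$. At $\xi^0$,
\[
\omega\operatorname{Hess}\omega=\operatorname{diag}(c_j)-\omega^{-2}ss^\top.
\]
Let $k$ be the number of $j$ with $c_j=0$. If $k=0$, the rank is at least $d-1$. If $k\geq1$, we may assume by symmetry that $\xi_1^0=\dots=\xi_k^0=\pi/2$. The kernel is then
\[
H=\{z:z_1+\dots+z_k=0,\ z_j=0\text{ for }j>k\},
\]
of dimension $k-1$. So for $k\leq2$, \eqref{eq:rank} gives $\alpha^*\geq(d-1)/2\geq\sigma_d$.

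Let $k\geq3$. For $z\in H$,
\[
\omega(\xi^0+z)^2=\omega(\xi^0)^2-\tfrac13\mathcal C(z)+O(|z|^5),\qquad\mathcal C(z)=z_1^3+\dots+z_k^3.
\]
We claim that $\mathcal C$, as a form on $H$, has index at least $(k-1)/3$ at $0$. Its nonzero complex critical points satisfy $z_1^2=\dots=z_k^2$, so they exist only for even $k$ and form finitely many lines. At such a point the Hessian is a multiple of $\sum z_j\zeta_j^2$, whose kernel in the complexification of $H$ is the line itself. Hence the projective cubic $\{\mathcal C=0\}$ is smooth for odd $k$, and has only ordinary double points for even $k$.

Blow up the origin, and then the strict transforms of these lines. This is a resolution as in Lemma~\ref{lem:known}~(v). The first exceptional divisor has ratio $(b_i+1)/a_i=(k-1)/3$. The others occur only for $k\geq4$, and have ratio $(k-2)/2\geq(k-1)/3$. This proves the claim. By \eqref{eq:rank},
\[
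\alpha^*(\omega,\xi^0)\geq\frac{d-k+1}2+\frac{k-1}3=\frac{3d-k+1}6\geq\sigma_d.\qedhere
\]
\end{proof}

\begin{proof}[Proof that $\sigma(J)\geq\sigma_d$ in Theorem~\ref{thm:lattice} (ii)]
Take $N\geq4$. If $\mu$ and $\delta$ are small, then $\mu^{-1}\omega_J(\mu\zeta)$ is close to $|\zeta|$ in $C^2$ on $1/2\leq|\zeta|\leq2$. So there is $c>0$, independent of $J$, such that the Hessian of $\omega_J$ has rank at least $d-1$ for $0<|\xi|\leq c$. In this region $\alpha^*\geq(d-1)/2\geq\sigma_d$.

On the compact set $|\xi|\geq c$, the function $\omega_J$ is close to $\omega_{J_0}$ in $C^N$. By Lemma~\ref{lem:standard}, Lemma~\ref{lem:semi}~(ii) and a finite covering, we have $\alpha^*(\omega_J,\xi)\geq\sigma_d$ there, provided that $N$ is large and $\delta$ is small.
\end{proof}

\section{Sharpness of the exponents}

Both lower bounds come from testing on a box on which the phase is almost constant. For the lattice we use the boxes of \cite{YZ}.

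\begin{lemma}\label{lem:box}
Let $w_j\in(0,1)$, put $|w|=\sum w_j$, and suppose that every Taylor monomial of $f$ at $0$ has weight at least $1$. Then the uniform oscillation index of $f$ at $0$ is at most $|w|$.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:main} holds near $0$ with exponent $\beta$, and fix an admissible smooth amplitude $a$ equal to $1$ near $0$. Let $\phi\geq0$ be a nonzero bump function, and put $\phi_\lambda(x)=\phi(\lambda^{w_1}x_1,\dots,\lambda^{w_n}x_n)$. If the support of $\phi$ is small, then $|\lambda f|\leq1$ on $\supp\phi_\lambda$ for large $\lambda$. Hence
\[
\lambda^{-|w|}\lesssim|I(\lambda;f,\phi_\lambda a)|\lesssim\int|\widehat\phi_\lambda(\eta)|\,|I(\lambda;f+\lambda^{-1}\eta\cdot x,a)|\,d\eta.
\]
The $L^1$ norm of $\widehat\phi_\lambda$ does not depend on $\lambda$. Since all $w_j<1$, the region $|\eta|\geq c\lambda$ gives a rapidly decreasing contribution for each $c>0$. So the right side is $O(\lambda^{-\beta})$, and $\beta\leq|w|$.
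\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:newton}]
In case (i), we have $\alpha(f_0,0)=|w|$ by the classical formula for weighted homogeneous isolated singularities \cite{Ma2,AGV}. Lemma~\ref{lem:semi}~(iii) gives $\alpha(f,0)\geq|w|$. The result follows from Lemma~\ref{lem:semi}~(i), Theorem~\ref{thm:main} and Lemma~\ref{lem:box}.

In case (ii), all Taylor polynomials of $f$ of high degree have the same Newton diagram and the same principal part. Their index is $1/h$ by \cite{EL,Sa1}. So $\alpha(f,0)=1/h$, and the uniform index is at least $1/h$.

For the reverse inequality, take a supporting hyperplane $\{w\cdot\gamma=1\}$ of the Newton polyhedron at $(h,\dots,h)$. Then $|w|=1/h$. All $w_j$ are positive, since the polyhedron meets every axis. For each $j$, the face cut out by this hyperplane has a vertex $\gamma$ with $\gamma_j\geq1$. As $|\gamma|\geq2$, this forces $w_j<1$. Lemma~\ref{lem:box} now applies.
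\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:lattice} (ii)]
Let $J$ be invariant under permutations, and put $e=d^{-1/2}(1,\dots,1)$. At a point $\theta(1,\dots,1)$, the Hessian of $\omega_J$ commutes with all permutations, so it acts on $e^\perp$ as a scalar. For $J_0$ this scalar is $\cos\theta/\omega_{J_0}$, which has opposite signs at $\theta=\pi/3$ and $\theta=2\pi/3$. If $\delta$ is small, it therefore vanishes for $J$ at an intermediate point $\xi^*$, and $v^*=\nabla\omega_J(\xi^*)\neq0$. For small $z\in e^\perp$ and $r\in\R$,
\begin{equation}\label{eq:flat}
\omega_J(\xi^*+z+re)=\omega_J(\xi^*)+v^*\cdot(z+re)+O(r^2+|z|^3).
\end{equation}

For large $t>0$, define $\phi_t$ on $\Z^d$ through its Fourier series by
\[
\widehat\phi_t(\xi^*+z+re)=\phi(t^{1/3}z+t^{1/2}re),
\]
where $\phi\geq0$ is a nonzero bump function with small support. Then $\|\phi_t\|_{\ell^1}\lesssim1$, and $\int\widehat\phi_t$ is a positive constant times $t^{-(d-1)/3-1/2}=t^{-\sigma_d}$. Let $x_t$ be a lattice point nearest to $tv^*$. We have
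\[
(G_J(\cdot,t)*\phi_t)(x_t)=\frac1{2i(2\pi)^d}\int\bigl(e^{i(x_t\cdot\xi+t\omega_J)}-e^{i(x_t\cdot\xi-t\omega_J)}\bigr)\frac{\widehat\phi_t(\xi)}{\omega_J(\xi)}\,d\xi.
\]
By \eqref{eq:flat}, the second phase varies by at most $1$ on the support of $\widehat\phi_t$. Its contribution therefore has modulus at least $ct^{-\sigma_d}$. The first phase has gradient $2tv^*+o(t)$, while each derivative of the amplitude costs at most $t^{1/2}$. Repeated integration by parts shows that its contribution decreases rapidly. Thus
\[
t^{-\sigma_d}\lesssim\|\phi_t\|_{\ell^1}\sup_x|G_J(x,t)|\lesssim\sup_x|G_J(x,t)|.
\]
The same holds for negative $t$, because $G_J$ is odd in $t$. Comparison with part (i) gives $\sigma(J)\leq\sigma_d$, and hence $\sigma(J)=\sigma_d$.
\end{proof}

\section*{Declaration on the Use of AI}
This paper was written by an AI system.

\end{document}
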